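\documentclass[11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\cP}{\mathcal P}

\title{\bf Random walk entropy beyond the Varopoulos bound,\\ and a rigidity theorem for total variation decay}
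\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the entropy of the random walk on any group of exponential growth is at least of order $n^{1/3}(\log n/\log\log n)^{2/9}$. This improves the bound $n^{1/3}$ given by Varopoulos's theorem, which is optimal for return probabilities. We also prove a structure theorem for infinite groups on which the total variation distance between walks started at neighbouring points is $O(n^{-1/2})$. Every such group virtually surjects onto $\Z$, and is an extension of a virtually metabelian group by a normal subgroup that is locally of subexponential growth.
\end{abstract}

\section{Introduction}

How much does the geometry of a group force its random walk to spread out? One general answer passes through isoperimetry. If the entropy of the walk is small, then walks started at neighbouring points are close in total variation \cite{BDKY,EK}. By a theorem of Hutchcroft and Lopez \cite{HL}, this produces a set of small boundary whose volume is controlled by the entropy. By the inequality of Coulhon and Saloff-Coste \cite{CSC}, such a set limits the volume growth. This paper concerns the two extreme cases of this argument. We show that its conclusion about the entropy can be improved by an unbounded factor, and in Section~\ref{subsec:rigidity} we describe the structure of groups whose total variation distance decays as fast as it does on $\Z^d$.

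\medskip

We first fix notation. Let $\Gamma$ be a group with a finite symmetric generating set $S\not\ni\mathrm{id}$ of size $M$, and let $\Gr(r)$ be the number of elements $g$ of word length $|g|\leq r$. Let $\mu$ give mass $1/2$ to the identity and mass $1/(2M)$ to each element of $S$. We write $(X_n)$ for the random walk with step law $\mu$ started at the identity, $\mu^n$ for the law of $X_n$, and $P$ for the transition operator. Given a measure $\nu$ on $\Gamma$, we write $g\nu$ for its left translate, so that $g\nu(A)=\nu(g^{-1}A)$. The \textbf{entropy} and the \textbf{total variation profile} are
\[
H_n=H(\mu^n)=-\sum_x\mu^n(x)\log\mu^n(x)\qquad\text{and}\qquad \TV_n=\max_{s\in S}\|s\mu^n-\mu^n\|_{\TV}.
\]

In its sharp form (see \cite{Gournay}), the argument above gives $\log\Gr(c\sqrt{n/H_n})\preceq H_n$. For groups of exponential growth this says that $H_n\succeq n^{1/3}$, which also follows from Varopoulos's estimate $\mu^n(\mathrm{id})\leq\exp(-cn^{1/3})$ \cite{Varopoulos,HSC}. A folklore conjecture, recorded in \cite{Gournay}, predicts that $H_n\succeq n^{1/2}$. To our knowledge, no improvement on $n^{1/3}$ was known for general groups of exponential growth. Our main theorem provides one.

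\begin{theorem}\label{thm:main}
There is a universal constant $c>0$ with the following property. Let $\Gamma$ be a group with a symmetric generating set of size $M$. Let $n\geq1$ and $h\geq 1/c$ satisfy $h\geq 2H_n+\log(n+1)+1$ and $n\geq 4Mh(\log h)^2$. Then
\[
\Gr\left(c\,\sqrt{\frac{n}{Mh}}\left(\frac{\log h}{\log\log h}\right)^{1/3}\right)\leq 2e^{10h}.
\]
\end{theorem}

The distance $\sqrt{n/(Mh)}$ is the one up to which the entropy guarantees that two walks overlap at time $n$. The theorem says that the entropy continues to control the volume of balls well past this distance.

\begin{corollary}\label{cor:main}
If $\log\Gr(r)\succeq r^\alpha$ for some $\alpha\in(0,1]$, then
\[
H_n\succeq\left[n\left(\frac{\log n}{\log\log n}\right)^{2/3}\right]^{\alpha/(\alpha+2)}.
\]
In particular, every group of exponential growth satisfies $H_n\succeq n^{1/3}(\log n/\log\log n)^{2/9}$.
\end{corollary}

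\begin{example}
The lamplighter group $\Z_2\wr\Z$ has exponential growth and satisfies $-\log\mu^n(\mathrm{id})\asymp n^{1/3}$. Corollary~\ref{cor:main} therefore cannot be obtained by bounding the entropy below by $-\log\mu^n(\mathrm{id})$. This group also carries, for each $r$, a probability measure of entropy $O(r)$ that every generator moves by $O(1/r)$ in Hellinger distance. If we had $H_n\asymp n^{1/3}$, then $\mu^n$ would have exactly these two properties with $r=n^{1/3}$. The proof must thus use more about the walk than its entropy and its almost-invariance.
\end{example}

\begin{remark}
The additional input is a martingale bound. Although $\TV_n$ may be much larger than $n^{-1/2}$, the probability of ending in any \emph{fixed} set has a small gradient at typical points of the trajectory. The sets that witness a large total variation distance must therefore keep changing as the walk moves. We show that the sets responsible for volume growth cannot do this, because each substantial change uses up a definite part of the entropy. We do not reach the conjectured exponent $1/2$. Each iteration of our argument multiplies an error term by a fixed factor, which allows only logarithmically many iterations.
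\end{remark}

\noindent\textbf{Related work and methods.}
For the displacement, the diffusive lower bound $\E|X_n|\succeq n^{1/2}$ holds on every infinite group by a theorem of Lee and Peres \cite{LP}. We refer to \cite{BZ} for the known joint behaviours of displacement and entropy. Gournay \cite{Gournay} removed a logarithmic loss from the inequality of \cite{HL} for groups, and discussed its relation to the entropy conjecture. As in \cite{HL}, we work with a walk killed at a geometric time. Our basic tool, Lemma~\ref{lem:ladder}, is a conditional version of the entropic Ruzsa triangle inequality \cite{Ruzsa,Tao}. We use it to forbid a triangular pattern of incidences, and deduce that a family of sets is well approximated by one finite partition. This is modelled on the regularity lemma for stable graphs \cite{MS}; see \cite{Hrushovski} for an earlier use of stability in the study of growth.

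\subsection{Groups with diffusive total variation decay}\label{subsec:rigidity}

We now turn to the estimate $\TV_n=O(n^{-1/2})$. It holds on bounded-degree graphs of non-negative Ollivier--Ricci curvature \cite{Salez,MunchSalez}, and it is the only consequence of curvature used in \cite{HL}. Such graphs are now known to have polynomial growth \cite{BHM,BCH,DLZ}. The estimate by itself allows exponential growth, since it holds on $\Z_2\wr\Z$ \cite{Gournay}. Our second theorem shows that it still has strong algebraic consequences. As in the lamplighter group, all exponential growth must come from motion in a Euclidean space.

\begin{theorem}\label{thm:rigidity}
Let $\Gamma$ be an infinite finitely generated group with $K:=\limsup_n\sqrt n\,\TV_n<\infty$. Then $\Gamma$ acts isometrically and with unbounded orbits on $\R^d$ for some $1\leq d\leq 8K^2$, in such a way that
\begin{equation}\label{eq:growth_rate}
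\lim_{j\to\infty}\frac1j\log|\Lambda^j|\leq C\max_{g\in\Lambda}\|g\cdot0\|\qquad\text{for every finite non-empty }\Lambda\subseteq\Gamma,
\end{equation}
where $C$ does not depend on $\Lambda$. Consequently, $\Gamma$ has a normal subgroup $\Gamma_0$ such that $\Gamma/\Gamma_0$ is infinite and virtually metabelian and every finitely generated subgroup of $\Gamma_0$ has subexponential growth. In particular, a finite-index subgroup of $\Gamma$ surjects onto $\Z$.
\end{theorem}

The dimension bound is sharp up to a constant factor, since $K^2=d/\pi$ for $\Z^d$. The theorem implies that $\limsup\sqrt n\,\TV_n=\infty$ for every infinite finitely generated group that is simple or torsion. Together with Gromov's theorem \cite{Gromov}, it implies that a group with $\TV_n=O(n^{-1/2})$ and no subgroup of intermediate growth is elementary amenable. The proof also shows that $\Gamma$ has Shalom's property $H_{\mathrm{FD}}$ \cite{Shalom}. The closest earlier results that we know of derive this property from slow entropy growth \cite{Ozawa}, from cautiousness of the walk \cite{EO}, and from controlled F{\o}lner pairs \cite{EZ}. See \cite{EZ2} for recent work on these notions.

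\section{Entropy estimates for the killed random walk}\label{sec:estimates}

This section collects the three estimates used in the proof of Theorem~\ref{thm:main}. Fix $n$ and $h$ as in that theorem, and set
\[
\lambda=\frac n{n+1},\qquad \nu=(1-\lambda)\sum_{t\geq0}\lambda^t\mu^t,\qquad \rho=\sqrt{\frac n{4Mh}}.
\]
Thus $\nu$ is the law of the walk at an independent geometric time of mean $n$, and it has full support. The geometric time has entropy at most $1+\log(n+1)$, and $H_t\leq(1+t/n)H_n$ by monotonicity and subadditivity. It follows that $H(\nu)\leq h$.

We write $\KL$ for relative entropy and $\alpha|_E$ for the measure $\alpha$ conditioned on $E$. For a finite partition $\cP$ of $\Gamma$, we write $\|\alpha-\beta\|_\cP$ for the maximum of $|\alpha(D)-\beta(D)|$ over unions $D$ of cells of $\cP$.

\begin{lemma}\label{lem:walk}
The following hold for all $x,g\in\Gamma$ and $1\leq t\leq n$.
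\begin{enumerate}
\item[(i)] $\|\mu^t*\nu-\nu\|_{\TV}\leq t/n$ and $\E\KL(X_t\nu\,\|\,\nu)\leq t/(2M\rho^2)$.
\item[(ii)] Let $\alpha=xg\nu$, $\beta=x\nu$ and $\delta=|g|/\rho$. Then for every $E\subseteq\Gamma$,
\[
\|\alpha-\beta\|_{\TV}\leq\delta,\qquad \alpha(\{\alpha>4\beta\})\leq4\delta^2,\qquad \sum_{y\in E}|\alpha(y)-\beta(y)|\leq\delta\bigl(2\sqrt{\beta(E)}+\delta\bigr).
\]
\item[(iii)] If $\cP$ is a finite partition and $\tau$ is uniform on $\{0,\ldots,t-1\}$ and independent of the walk, then
\[
\E\max_{s\in S}\|xX_\tau s\nu-xX_\tau\nu\|_\cP^2\leq\frac{eM\log|\cP|}t.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
We have $\nu\geq\lambda^t\mu^t*\nu$. This bounds the total variation distance in (i) by $1-\lambda^t\leq t/n$. It also gives
\[
\E\KL(X_t\nu\,\|\,\nu)=-H(\nu)-\sum_y(\mu^t*\nu)(y)\log\nu(y)\leq(\lambda^{-t}-1)H(\nu)\leq\frac{2th}n=\frac t{2M\rho^2}.
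\]

Taking $t=1$ shows that $\|\sqrt{s\nu}-\sqrt\nu\|_2^2\leq\KL(s\nu\,\|\,\nu)\leq\rho^{-2}$ for each $s\in S$. By the triangle inequality, $\|\sqrt\alpha-\sqrt\beta\|_2\leq\delta$. The first and third bounds in (ii) follow by Cauchy--Schwarz. The second holds because $\sqrt\alpha-\sqrt\beta>\sqrt\alpha/2$ wherever $\alpha>4\beta$.

For (iii), let $\eta(x)$ be the entropy of $\cP$ under $x\nu$. The entropy of a mixture is the mean entropy of its components plus their mean relative entropy with respect to the mixture. Since $x\nu=(1-\lambda)\delta_x+\lambda\sum_g\mu(g)\,xg\nu$, Pinsker's inequality gives
\[
\eta(x)\geq\lambda P\eta(x)+\frac\lambda M\sum_{s\in S}\|xs\nu-x\nu\|_\cP^2.
\]
Iterate this $t$ times, and use that $0\leq\eta\leq\log|\cP|$ and $\lambda^n\geq1/e$.
\end{proof}

The other two estimates use the Gibbs variational inequality: if $R\geq0$ is a random variable, then
\begin{equation}\label{eq:Gibbs}
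\E'\log R\leq\log\E R+\KL(\P'\,\|\,\P).
\end{equation}
We let $\Gamma$ act on tuples by left multiplication in every coordinate. In the next lemma, one should think of $V_lY_i$ as an observation of the signal $V_l$ through the noise $Y_i$. The lemma limits how often a noise can reveal a signal that all the previous noises conceal.

\begin{lemma}\label{lem:ladder}
On a countable probability space with measure $\P$, let $V_2,\ldots,V_k\in\Gamma$ and $Y_1,\ldots,Y_k\in\Gamma^N$ be independent. Suppose that the law $p_l$ of each $Y_l$ has full support. Let $q_l$ be the law of $V_lY_l$, and let $q_l'$ be any probability measure on $(\Gamma^N)^{l-1}$. Let $\P'$ be a finitely supported probability measure with $\KL(\P'\,\|\,\P)\leq\Delta$, under which the first coordinate of $Y_1$ lies in a finite set $F$. Then
\[
\sum_{l=2}^k\E'\left[\log\frac{p_l(Y_l)}{q_l(V_lY_l)}-\log\frac{p_1(Y_1)\cdots p_{l-1}(Y_{l-1})}{q'_l(V_lY_1,\ldots,V_lY_{l-1})}\right]\leq\log|F|+k\Delta.
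\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:ladder}]
Let $\Psi_l(y_1,\ldots,y_l)=\sum_{z\in\Gamma}\prod_{i\leq l}p_i(zy_i)\in(0,1]$. This function is $\Gamma$-invariant and satisfies $\sum_{y_l}\Psi_l=\Psi_{l-1}$. Evaluating each $\Psi_l$ at $(Y_1,\ldots,Y_l)$, define
\[
\phi_l=\log\frac{\Psi_l}{\prod_{i\leq l}p_i(Y_i)}\geq0,\qquad
R_l=\frac{\Psi_l}{\Psi_{l-1}}\cdot\frac{q_l'(V_lY_1,\ldots,V_lY_{l-1})}{q_l(V_lY_l)\prod_{i<l}p_i(Y_i)}\quad(l\geq2).
\]
The $l$th bracket in the statement equals $\log R_l+\phi_{l-1}-\phi_l$. Summing over the values $y_i$ of $V_lY_i$ and using invariance, we find
\[
\E R_l=\sum_{y_1,\ldots,y_l}q_l'(y_1,\ldots,y_{l-1})\frac{\Psi_l(y_1,\ldots,y_l)}{\Psi_{l-1}(y_1,\ldots,y_{l-1})}\cdot\frac{\E\,p_l(V_l^{-1}y_l)}{q_l(y_l)}=1,
\]
because the last fraction is $1$. Hence $\E'\log R_l\leq\Delta$ by \eqref{eq:Gibbs}, and the sum in the statement is at most $(k-1)\Delta+\E'\phi_1$. Finally, writing $y^1$ for the first coordinate of $y$,
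\[
\E\bigl[e^{\phi_1}\mathbf 1(Y_1^1\in F)\bigr]=\sum_{y:\,y^1\in F}\ \sum_zp_1(zy)=|F|.
\]
So $\E'\phi_1\leq\log|F|+\Delta$, again by \eqref{eq:Gibbs}.
\end{proof}

We will record the statement that a signal is concealed in a form that passes to subsets. A \textbf{model} is a sequence $(Q_j)_{j\geq1}$ in which $Q_j$ is a probability measure on $\Gamma^j$. Given a model, we say that $E\subseteq\Gamma$ is \textbf{$(A,a)$-predicted at $u\in\Gamma$} if
\begin{equation}\label{eq:predicted}
Q_j(y_1,\ldots,y_j)\geq e^{-A-ja}\prod_{i=1}^ju\nu(y_i)\qquad\text{for all $j\geq1$ and }y_1,\ldots,y_j\in E.
\end{equation}
Here $A$ is a cost paid once and $a$ is a cost paid for each observation.

\begin{lemma}\label{lem:model}
Let $q$ be a fully supported probability measure on $\Gamma^N$. There is a model, depending only on $q$, with the following property. If $u\in\Gamma$, if $E\subseteq\Gamma$ is finite and non-empty, and if $\sigma=(u\nu)|_E$ satisfies $\KL(\sigma^{\otimes N}\|\,q)\leq A$, then $E$ has a subset of $\sigma$-measure at least $1/2$ that is $(A,2A/N+2)$-predicted at $u$.
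\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:model}]
For $z\in\Gamma^N$ and $1\leq i\leq N$, let $q_{z,i}$ be the conditional law under $q$ of the $i$th coordinate, given that the earlier coordinates agree with those of $z$. Define
\[
Q_j=\frac1N\sum_{i,z}q(z)\,q_{z,i}^{\otimes j}\qquad\text{and}\qquad f(y)=\frac1N\sum_{i,z}\sigma^{\otimes N}(z)\log\frac{\sigma(y)}{q_{z,i}(y)}\quad(y\in E).
\]
The chain rule for relative entropy gives $\int f\,d\sigma\leq A/N$. Jensen's inequality gives $\int e^{-f}d\sigma\leq1$, so the negative part of $f$ has integral at most $1$. By Markov's inequality, $E'=\{f\leq2A/N+2\}$ has $\sigma(E')\geq1/2$. Applying \eqref{eq:Gibbs} to the variable $(z,i)$ gives
\[
\log Q_j(y_1,\ldots,y_j)\geq-A+\sum_{l=1}^j\bigl(\log\sigma(y_l)-f(y_l)\bigr)
\]
for all $y_1,\ldots,y_j\in E$. Since $\sigma\geq u\nu$ on $E$, the set $E'$ is as required.
\end{proof}

\section{Covering balls beyond the overlap distance}\label{sec:cover}

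We now prove Theorem~\ref{thm:main}. Fix $\eps\leq1/100$ such that $1/\eps$ is an integer and $\rho\geq1/\eps$. Let $W=(W_0,\ldots,W_R)$ be a random path with $W_0=\mathrm{id}$ and $W_t^{-1}W_{t+1}\in S\cup\{\mathrm{id}\}$. Its law is arbitrary for now, and we will eventually take $W_R$ to be uniform in a ball.

An \textbf{$(A,a)$-cover at time $t$} consists of a deterministic model and a set $Z\subseteq\Gamma$ partitioned into at most $e^a$ \textbf{pieces}, each of which is $(A,a)$-predicted at $W_t$. The set and its pieces are functions of $W$. The \textbf{mass} of the cover is $\E[W_t\nu(Z)]$. Covers can be modified in two elementary ways.
\begin{itemize}
\item \emph{Union.} The union of two $(A,a)$-covers at time $t$ is an $(A,a+1)$-cover at time $t$, using the average of the two models.
\item \emph{Transport.} Let $Z$ be an $(A,a)$-cover at time $t$ and let $|t'-t|\leq\eps\rho$. Then $Z\cap\{W_{t'}\nu\leq4W_t\nu\}$ is an $(A,a+2)$-cover at time $t'$. By Lemma~\ref{lem:walk}(ii), the discarded set has $W_{t'}\nu$-measure at most $4\eps^2$, and the mass decreases by at most $\eps+4\eps^2$.
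\end{itemize}
Transport alone may lose all the mass within a distance of order $\rho$. The key proposition says that a cover which is losing mass at this rate can be enlarged.

\begin{prop}\label{prop:key}
Let $0\leq A\leq h$ and $1\leq a\leq\eps^{25}h$. For every $(A,a)$-cover $Z$ at time $t$, there is an $(A+\eps^2h,\eps^{-25}a)$-cover $Z'$ at time $t$ such that
\[
\E\max_{s\in S}\bigl|W_ts\nu(Z)-W_t\nu(Z)\bigr|\leq\frac9\rho\sqrt{\eps+\xi},\qquad\text{where }\xi=\E\bigl[W_t\nu(Z'\setminus Z)\bigr].
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Put $A'=A+\eps^2h$ and $a'=\eps^{-25}a$, and set
\[
k=\eps^{-4},\qquad m=\eps^{-5},\qquad\gamma=e^{-3am},\qquad T=\eps^{-6}a,\qquad b=\eps^{-17}a,\qquad N=\lfloor\eps^{24}h/a\rfloor.
\]
Our assumptions ensure that $N\geq1$, that $2A'/N+2\leq a'$, and that $2/\gamma\leq e^{a'}$.

\medskip
\noindent\emph{Step 1: The new cover.}
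Let $q=\E[(W_t\nu)^{\otimes N}]$ and take the model given by Lemma~\ref{lem:model}. For each value of $W_t$, choose a maximal family of disjoint sets that are $(A',a')$-predicted at $W_t$ and have $W_t\nu$-measure at least $\gamma/2$. There are at most $2/\gamma$ of them, so their union $Z'$ is an $(A',a')$-cover. By maximality and Lemma~\ref{lem:model},
\begin{equation}\label{eq:revealed}
\KL\bigl(((W_t\nu)|_E)^{\otimes N}\,\big\|\,q\bigr)>A'\quad\text{for every finite $E\subseteq\Gamma\setminus Z'$ with }W_t\nu(E)\geq\gamma.
\end{equation}

\medskip
\noindent\emph{Step 2: Copies of the cover along a random walk.}
Let $t_0=\lceil MT\rho^2\rceil$, and note that $mt_0\leq2mMT\rho^2\leq\eps n$. Let $x_0=\mathrm{id},x_1,\ldots,x_m$ have independent increments $x_{j-1}^{-1}x_j$, each distributed as $X_\tau$ with $\tau$ uniform on $\{0,\ldots,t_0-1\}$. Independently, let $W^1,\ldots,W^m$ be independent copies of $W$. Define
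\[
\nu_j=x_j\nu,\qquad v_j=W^j_tx_j^{-1},\qquad Z_j=v_j^{-1}Z(W^j),\qquad Z_j'=v_j^{-1}Z'(W^j).
\]
Thus $v_j$ carries $(\nu_j,Z_j,Z_j')$ to a copy of $(W_t\nu,Z,Z')$. Let $B_j$ be the finite set
\[
B_j=\bigl\{y\notin Z_j':\ \nu_j(y)\geq e^{-h/\eps},\text{ and }\nu_j(y)\leq e^b\nu_i(y)\text{ for all }1\leq i<j\bigr\}.
\]
By Markov's inequality, $\nu_j(\{\nu_j<e^{-h/\eps}\})\leq\eps$ and $\nu_j(\{\nu_j>e^b\nu_i\})\leq(\KL(\nu_j\|\nu_i)+1)/b$. Lemma~\ref{lem:walk}(i) gives $\E\KL(\nu_j\|\nu_i)\leq mT$ for $i<j$. Hence
\begin{equation}\label{eq:leftover}
\E\,\nu_j\bigl(\Gamma\setminus(B_j\cup Z_j')\bigr)\leq\eps+2m^2T/b=3\eps.
\end{equation}

Let $\cP_j$ be the partition of $\Gamma$ generated by the translated pieces of $Z_1,\ldots,Z_j$, so that $|\cP_j|\leq(e^a+1)^j\leq e^{2am}$. Define
\[
D_j=\bigcup\bigl\{C\in\cP_{j-1}:\nu_j(C\cap B_j)<\gamma\bigr\}\qquad\text{and}\qquad G_j=Z_j\setminus D_j.
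\]
We will show that $D_j$ approximates $Z_j$ for some $j$.

\medskip
\noindent\emph{Step 3: With probability at least $1-\eps$, no point lies in $k$ of the sets $G_j$.}
Condition on $x_1,\ldots,x_m$, and suppose that the conditional probability of such a point exceeds $\eps$. Then there are indices $j_1>\cdots>j_k$ for which the event $\mathcal E=\{G_{j_1}\cap\cdots\cap G_{j_k}\neq\emptyset\}$ has probability at least $\eps2^{-m}$. On $\mathcal E$, let $y$ be the first point of this intersection in a fixed enumeration of $\Gamma$, and let $E_l$ be the intersection of $B_{j_l}$ with the cell of $\cP_{j_l-1}$ containing $y$. These sets have two properties:
\begin{enumerate}
\item[(a)] $\nu_{j_l}(E_l)\geq\gamma$, because $y\notin D_{j_l}$.
\item[(b)] If $i<l$, then $E_i$ lies in the piece of $Z_{j_l}$ that contains $y$, because $j_l\leq j_i-1$.
\end{enumerate}

Let $\P$ be the joint law of $W^1,\ldots,W^m$ and independent tuples $Y_l$ with laws $p_l=\nu_{j_l}^{\otimes N}$. Define $\P'$ by first conditioning the paths on $\mathcal E$, and then sampling the $Y_l$ independently from $(\nu_{j_l}|_{E_l})^{\otimes N}$. By (a),
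\[
\KL(\P'\,\|\,\P)\leq\log(2^m/\eps)+kN\log(1/\gamma)\leq5amkN\leq5\eps^{15}h=:\Delta.
\]
We apply Lemma~\ref{lem:ladder} with $V_l=v_{j_l}$, so that $q_l=q$. We take $q_l'=Q_{(l-1)N}$ from the model of the original cover $Z$, and $F=\{\nu_{j_1}\geq e^{-h/\eps}\}$. By (a) and \eqref{eq:revealed}, applied to the set $V_lE_l$,
\[
\E'\log\frac{p_l(Y_l)}{q(V_lY_l)}\geq A'-N\log(1/\gamma)\geq A+\eps^2h-\Delta.
\]
On the other hand, by (b), under $\P'$ all coordinates of $V_lY_1,\ldots,V_lY_{l-1}$ lie in a single piece of $Z(W^{j_l})$. Moreover, $\nu_{j_i}\leq e^b\nu_{j_l}$ on $E_i$ for $i<l$. Therefore \eqref{eq:predicted} gives
\[
\log\frac{p_1(Y_1)\cdots p_{l-1}(Y_{l-1})}{q_l'(V_lY_1,\ldots,V_lY_{l-1})}\leq A+kN(a+b)\leq A+2\eps^3h\qquad\text{$\P'$-almost surely.}
\]
The lemma now yields $(k-1)(\eps^2h-2\eps^3h-\Delta)\leq h/\eps+k\Delta$. The left side is at least $h/(2\eps^2)$ and the right side is at most $2h/\eps$, which is a contradiction.

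\medskip
\noindent\emph{Step 4: Conclusion.}
By Step 3, $\sum_{j=1}^m\E\,\nu_m(G_j)\leq k+\eps m=2\eps m$. The set $G_j$ is determined by $(x_i,W^i)_{i\leq j}$. Given these variables, the conditional mean of $\nu_m$ is within $\eps$ of $\nu_j$ in total variation, by Lemma~\ref{lem:walk}(i). We may therefore fix $j$ such that $\E\,\nu_j(Z_j\setminus D_j)\leq3\eps$. We also have $\nu_j(D_j\cap B_j)\leq e^{2am}\gamma\leq\eps$. Together with \eqref{eq:leftover}, this gives
\[
\E\,\nu_j(Z_j\triangle D_j)\leq7\eps+\xi.
\]
Since $D_j$ is a union of cells of $\cP_{j-1}$, Lemma~\ref{lem:walk}(ii) shows that for every $s\in S$,
\[
|x_js\nu(Z_j)-x_j\nu(Z_j)|\leq\|x_js\nu-x_j\nu\|_{\cP_{j-1}}+\frac1\rho\Bigl(2\sqrt{\nu_j(Z_j\triangle D_j)}+\eps\Bigr).
\]
The maximum over $s$ of the left side has the same law as the variable in the statement. The increment $x_{j-1}^{-1}x_j$ is independent of $(x_{j-1},\cP_{j-1})$. So by Lemma~\ref{lem:walk}(iii), the maximum of the first term on the right has second moment at most $2eMam/t_0\leq2e\eps/\rho^2$. The claim follows from Jensen's inequality, since $\sqrt{2e\eps}+2\sqrt{7\eps+\xi}+\eps\leq9\sqrt{\eps+\xi}$.
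\end{proof}

The proposition lets us move a cover a distance $L:=\lfloor\eps\rho\rfloor$ while losing much less than $\eps$ of its mass.

\begin{lemma}\label{lem:step}
Let $0\leq A\leq h$, $1\leq a\leq\eps^{26}h$ and $t+L\leq R$. If there is an $(A,a)$-cover of mass $w$ at time $t$, then there is an $(A+\eps^2h,\eps^{-26}a)$-cover of mass at least $w-20\eps^{3/2}$ at time $t+L$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $Z$ be the given cover. For $t\leq i\leq t+L$, let $Z^{(i)}$ be its transport to time $i$, which is an $(A,3a)$-cover. Apply Proposition~\ref{prop:key} to $Z^{(i)}$, and let $\xi_i$ be the resulting value of $\xi$.

Suppose first that $\xi_i\geq3\eps$ for some $i$. Take the union of $Z^{(i)}$ with the cover provided by the proposition, and transport it to time $t+L$. The result is an $(A+\eps^2h,3\eps^{-25}a+3)$-cover of mass at least $w+3\eps-2(\eps+4\eps^2)\geq w$, which suffices.

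Suppose instead that $\xi_i<3\eps$ for every $i$, and let $w_i=\E[W_i\nu(Z)]$. Applying the proposition to $Z^{(i)}$ and Lemma~\ref{lem:walk}(ii) to $Z\setminus Z^{(i)}$, we obtain
\[
|w_{i+1}-w_i|\leq\frac{18\sqrt\eps}\rho+\frac{5\eps}\rho\leq\frac{19\sqrt\eps}\rho\qquad(t\leq i<t+L).
\]
Hence $Z^{(t+L)}$ has mass at least $w-19\eps^{3/2}-4\eps^2\geq w-20\eps^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $\eps$ by $1/\eps=\lfloor(\log h/\log\log h)^{2/3}\rfloor$. If $c$ is small enough, then $\eps\leq1/100$ and $\rho\geq\log h\geq1/\eps$. Let $\ell=\lfloor\eps^{-3/2}/100\rfloor$ and $R=\ell L$. Then
\[
\ell\eps^2\leq1,\qquad\eps^{-26\ell}\leq h,\qquad R\geq\frac{\rho}{400\sqrt\eps}.
\]
It therefore suffices to prove that $\Gr(R)\leq2e^{10h}$.

Choose the law of $W$ so that $W_R$ is uniform in the ball of radius $R$. The set $Z=\Gamma$ with the model $Q_j=\nu^{\otimes j}$ is a $(0,1)$-cover of mass $1$ at time $0$. Applying Lemma~\ref{lem:step} $\ell$ times, we obtain an $(h,h)$-cover of mass at least $4/5$ at time $R$. Denote it by $Z$, and its model by $(Q_j)$.

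Let $Y$ have law $\nu$ and be independent of $W$. With probability at least $4/5-1/4>1/2$, we have both $W_RY\in Z$ and $\nu(Y)\geq e^{-4h}$. On this event, \eqref{eq:predicted} gives $Q_1(W_RY)\geq e^{-6h}$, so that $W_R$ belongs to the deterministic set
\[
\{Q_1\geq e^{-6h}\}\cdot\{\nu\geq e^{-4h}\}^{-1}.
\]
This set has at most $e^{10h}$ elements and contains at least half of the ball.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $h$ be $\delta$ times the claimed lower bound, where $\delta>0$ is a small constant. If $h\geq2H_n+\log(n+1)+1$ and $n$ is large, then Theorem~\ref{thm:main} applies. The radius $r$ in that theorem satisfies $r^\alpha\geq c'\delta^{-1-\alpha/2}h$, with $c'>0$ independent of $\delta$. For small $\delta$ this contradicts $\log\Gr(r)\leq10h+\log2$. Thus $2H_n>h-\log(n+1)-1$ for all large $n$.
\end{proof}

\section{Construction of the Euclidean action}\label{sec:rigidity}

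In this section we prove Theorem~\ref{thm:rigidity}, and we assume throughout that $K=\limsup\sqrt n\,\TV_n<\infty$. Recall that a \textbf{cocycle} for an orthogonal representation $\pi$ of $\Gamma$ on a real Hilbert space is a map satisfying $b(gg')=b(g)+\pi(g)b(g')$. It is \textbf{harmonic} if $\sum_s\mu(s)b(s)=0$. The theorem will follow from two propositions.

\begin{prop}\label{prop:dimension}
The range of every harmonic cocycle spans a space of dimension at most $8K^2$.
\end{prop}

\begin{prop}\label{prop:cocycle}
There are a harmonic cocycle $b$ and a constant $C$ such that $\lim_j\frac1j\log|\Lambda^j|\leq C\max_{g\in\Lambda}\|b(g)\|$ for every finite non-empty $\Lambda\subseteq\Gamma$.
\end{prop}

We deduce the first from the following lemma, which says that the gradient of a harmonic function cannot be concentrated on a set that the walk rarely visits.

\begin{lemma}\label{lem:sine}
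Let $f:\Gamma\to\R$ satisfy $Pf=f$, and suppose that $\psi(x)=\sum_s\mu(s)(f(xs)-f(x))^2$ is bounded. Then $|f(s)-f(\mathrm{id})|^2\leq16K^2\|P^m\psi\|_\infty$ for all $s\in S$ and $m\geq0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sine}]
We may assume that $f(\mathrm{id})=0$. Fix $\theta>0$ and let $u=\sin(\theta f/\sqrt n)$. By Taylor's theorem and harmonicity, $|u-Pu|\leq\theta^2\psi/(2n)$. Write $u=P^nu+\sum_{t<n}P^t(u-Pu)$. Every bounded function $\varphi$ satisfies $|P^t\varphi(s)-P^t\varphi(\mathrm{id})|\leq2\TV_t\|\varphi\|_\infty$, and for the terms with $t\geq m$ we apply this to $\varphi=P^m(u-Pu)$. This gives
\[
\left|\sin\frac{\theta f(s)}{\sqrt n}\right|\leq2\TV_n+\frac{\theta^2}n\Bigl(m\|\psi\|_\infty+\|P^m\psi\|_\infty\sum_{t<n}\TV_t\Bigr).
\]
Multiplying by $\sqrt n/\theta$ and letting $n\to\infty$, we get $|f(s)|\leq2K/\theta+2K\theta\|P^m\psi\|_\infty$. Now optimize over $\theta$.
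\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dimension}]
We may assume that $b(\Gamma)$ has dense span. As in \cite{Ozawa,EO}, consider the covariance operator $\Sigma=\sum_s\mu(s)\,b(s)\otimes b(s)$ and its averages $\Sigma_m=\E[\pi(X_m)\Sigma\pi(X_m)^*]$. Since the walk is lazy and symmetric, $\Sigma_m$ converges in Hilbert--Schmidt norm to the orthogonal projection $\overline\Sigma$ of $\Sigma$ onto the operators commuting with $\pi$.

Given a vector $v$, apply Lemma~\ref{lem:sine} to $f=\langle b(\cdot),v\rangle$. Here $P^m\psi(x)=\langle\Sigma_m\pi(x)^*v,\pi(x)^*v\rangle$ converges to $\langle\overline\Sigma v,v\rangle$ uniformly in $x$, so
\begin{equation}\label{eq:domination}
\langle b(s),v\rangle^2\leq16K^2\langle\overline\Sigma v,v\rangle\qquad\text{for all $s\in S$ and all $v$.}
\end{equation}
The kernel of $\overline\Sigma$ is thus an invariant subspace orthogonal to $b(S)$, and hence is zero. Since $\overline\Sigma$ is compact and positive, the Hilbert space is the orthogonal sum of its eigenspaces, which are finite-dimensional and invariant.

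Let $\Pi$ be the projection onto a finite sum of eigenspaces and let $J=\overline\Sigma^{-1}\Pi$. Taking $v=Jb(s)$ in \eqref{eq:domination} gives $\langle Jb(s),b(s)\rangle\leq16K^2$. Since $J$ commutes with $\pi$,
\[
\operatorname{rank}\Pi=\operatorname{tr}(J\overline\Sigma)=\operatorname{tr}(J\Sigma)=\sum_{s\in S}\mu(s)\langle Jb(s),b(s)\rangle\leq8K^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cocycle}]
Constants in this proof may depend on $(\Gamma,S)$. We first find a set of small boundary, following \cite{Gournay}. Since $s\mu^n\leq\mu^{n+1}/\mu(s)$, bounding relative entropy by the $\chi^2$-divergence gives
\[
H_{n+1}-H_n=\sum_{s\in S\cup\{\mathrm{id}\}}\mu(s)\KL(s\mu^n\,\|\,\mu^{n+1})\leq\sum_{s\in S\cup\{\mathrm{id}\}}\|s\mu^n-\mu^{n+1}\|_1\leq C\,\TV_n.
\]
Hence $H_n\leq C\sqrt n$. Let $r$ be a large integer and let $n=r^2$. The function $(\mu^n-\frac12e^{-2H_n})_+$ has total mass at least $1/4$ and support of size at most $2e^{2H_n}$. Since $\mu^n$ is symmetric, its gradient has $\ell^1$ norm at most $C\,\TV_n$. By the coarea formula, one of its non-empty superlevel sets $F$ satisfies $|F|\leq e^{Cr}$ and $|\partial F|\leq C|F|/r$, where $\partial F$ is the edge boundary.

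We next pass to $\ell^2$, using Ledoux's proof of Buser's inequality \cite{Ledoux}. The function $(1-P)\mathbf 1_F$ is a sum of one term $(\delta_x-\delta_y)/(2M)$ for each boundary edge $\{x,y\}$. Therefore
\[
\|\mathbf 1_F-P^m\mathbf 1_F\|_1\leq C|\partial F|\sum_{t<m}\TV_t\leq|F|/4\qquad\text{for }m=\lfloor cr^2\rfloor,
\]
provided $c$ is small enough. It follows that $f=(P^m\mathbf 1_F-\frac12)_+$ has support of size at most $2|F|$ and satisfies $\sum_{x\in F}f(x)\geq|F|/4$, so that $\|f\|_2^2\geq|F|/16$. Truncation does not increase the Dirichlet form, so the spectral theorem gives
\[
\langle(1-P)f,f\rangle\leq\langle(1-P)P^{2m}\mathbf 1_F,\mathbf 1_F\rangle\leq|F|/m\leq Cr^{-2}\|f\|_2^2.
\]
Let $f_r=P^rf/\|f\|_2$. Its support $F_r$ has size at most $e^{Cr}$, and the spectral theorem gives
\[
\|f_r\|_2\to1,\qquad\langle(1-P)f_r,f_r\rangle\leq Cr^{-2},\qquad\|(1-P)f_r\|_2^2\leq Cr^{-3}.
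\]

The maps $b_r(g)=r(f_r(\,\cdot\,g)-f_r)$ are cocycles for the right regular representation. They are uniformly bounded on $S$, and $\|\sum_s\mu(s)b_r(s)\|\to0$. Their limit $b$ along a non-principal ultrafilter, taken in the ultrapower of $\ell^2(\Gamma)$, is therefore a harmonic cocycle.

Let $\beta>\max_{g\in\Lambda}\|b(g)\|$. There are arbitrarily large $r$ with $\max_{g\in\Lambda}\|b_r(g)\|\leq\beta$. For such $r$ and $j=\lfloor r/\beta\rfloor$, every $g\in\Lambda^j$ satisfies $\|f_r(\,\cdot\,g)-f_r\|_2\leq1$. When $r$ is large, the two supports must then intersect, so that $g\in F_r^{-1}F_r$. Thus $|\Lambda^j|\leq e^{2Cr}$, and the limit in the statement, which exists by submultiplicativity, is at most $2C\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Since $\TV_n\to0$, the group is amenable. By a theorem of Mok and of Korevaar and Schoen (see \cite{Ozawa} for a proof), every infinite finitely generated amenable group has a non-zero harmonic cocycle. Let $b$ be the direct sum of such a cocycle with that of Proposition~\ref{prop:cocycle}. By Proposition~\ref{prop:dimension}, its range spans a copy of $\R^d$ with $1\leq d\leq8K^2$. The isometric action $g\cdot v=\pi(g)v+b(g)$ satisfies \eqref{eq:growth_rate}, and its orbits are unbounded because $\E\|b(X_n)\|^2=n\E\|b(X_1)\|^2$.

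Let $\Gamma_0$ be the kernel of this action. Its finitely generated subgroups have subexponential growth by \eqref{eq:growth_rate}. The amenable group $\pi(\Gamma)\leq O(d)$ is virtually solvable by the Tits alternative \cite{Tits}. The identity component of its closure is therefore a torus, so $\pi(\Gamma)$ is virtually abelian. It follows that $\Gamma/\Gamma_0$ is virtually metabelian. Being infinite and finitely generated, it has a finite-index subgroup that surjects onto $\Z$.
\end{proof}

\end{document}
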